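\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\M}{\mathsf{M}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}[defn]{Remark}
\newtheorem{sit}[defn]{}
\newtheorem{example}[defn]{Example}

\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{corollary}[defn]{Corollary}

\begin{document}
\title[Even Cycles and Disjoint Paths]{Shortest Even Cycles and Two Disjoint
Paths Can Be Measured in Time $\Ot(mn)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a randomized algorithm that computes the length of a shortest even
cycle in a digraph with $n$ vertices and $m\ge n$ arcs in time $\Ot(mn)$. The
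same bound holds for the least total length of two disjoint paths with
prescribed ends in an undirected graph. This improves on the bound
$\Ot(n^{3+\omega})$ of Bj\"orklund, Husfeldt, and Kaski, and shows that, up to
logarithmic factors, the shortest even cycle can be measured as fast as
breadth-first search measures the shortest cycle. The proof rests on a formula
for the permanent modulo $4$ in terms of first derivatives of the determinant.
\end{abstract}
\maketitle

\section{Cofactors and Derivations}

\begin{sit}
All rings are commutative. Write $X=(x_{ij})$ for an $n\times n$ matrix of
indeterminates over $\mathbb Z$, and put $x_\sigma=\prod_i x_{i\sigma(i)}$ for
a permutation $\sigma$ of $\{1,\dots,n\}$, so that
\[
\det X=\sum_\sigma \sgn(\sigma)\,x_\sigma,\qquad \per X=\sum_\sigma x_\sigma .
\]
An identity in $\mathbb Z[x_{ij}]$ specializes to matrices over any ring, and a
congruence modulo $4$ specializes to matrices over any ring in which $4=0$.

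We write $U\circ U$ for the matrix obtained by squaring each entry of $U$, we
write $E_{ij}$ for the matrix units, and $\one$ for the column of $n$ ones.
\end{sit}

\begin{sit}
Let $\partial_{ij}=\partial/\partial x_{ij}$. The entries of the adjoint
$Q=(q_{ij})=\adj X$ are the derivatives $q_{ji}=\partial_{ij}\det X$. The
derivation $\theta_{ij}=x_{ij}\partial_{ij}$ multiplies each monomial by the
exponent of $x_{ij}$ in it. Since the monomials of $\det X$ are squarefree of
degree $n$,
\begin{equation}\label{eq:euler}
\theta_{ij}^2\det X=\theta_{ij}\det X
\qquad\text{and}\qquad
\sum_{i,j}\theta_{ij}\det X=n\det X .
\end{equation}
\end{sit}

Buchweitz and Leuschke \cite{BL} factor the adjoint by treating minors as
derivatives and applying the product rule. We use their method twice. The first
application shows that, modulo the determinant, the adjoint is a column times
a row.

\begin{lemma}\label{lem:rankone}
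Let $U$ be an $n\times n$ matrix over a ring, and let $Q=\adj U$. Put
$p=Q\one$, $r^T=\one^TQ$, and $g=\one^TQ\one$. Then, for all $i,j$,
\[
g\,q_{ij}\equiv p_i\,r_j \pmod{\det U}.
\]
\end{lemma}

\begin{proof}
We may take $U=X$. Applying $\partial_{kl}$ to $XQ=\det(X)\id$ gives
$E_{kl}Q+X\,\partial_{kl}Q=q_{lk}\id$. Multiply on the left by $Q$ to obtain
\[
QE_{kl}Q+\det(X)\,\partial_{kl}Q=q_{lk}Q ,
\]
and sum over $k$ and $l$, using $\sum_{k,l}E_{kl}=\one\one^T$.
\end{proof}

\begin{remark}
The lemma is a form of Jacobi's theorem on the $2\times2$ minors of the adjoint.
It also follows from \cite[Theorem 2.1]{BL}, by which $QAQ^T$ is divisible by
$\det U$ for every alternating matrix $A$.
\end{remark}

The second application concerns the polynomial
\[
\Gamma=\sum_{i,j}(\theta_{ij}\det X)^2-n(\det X)^2 .
\]

\begin{lemma}\label{lem:pairs}
Let $\mu=x_\sigma x_\tau$. Suppose that $\sigma^{-1}\tau$ has exactly $c$
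cycles other than fixed points, of lengths $\ell_1,\dots,\ell_c$, and put
$\ell=\ell_1+\dots+\ell_c$. Then the coefficient of $\mu$ is
\begin{enumerate}
\item $\sgn(\sigma)\prod_{a=1}^c\bigl(1+(-1)^{\ell_a-1}\bigr)$ in
$\det X\cdot\per X$,
\item $2^c\sgn(\sigma\tau)$ in $(\det X)^2$, and
\item $-\ell\,2^c\sgn(\sigma\tau)$ in $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $x_{\sigma'}x_{\tau'}=\mu$ exactly when $(\sigma',\tau')$ arises from
$(\sigma,\tau)$ by exchanging the values $\sigma(i)$ and $\tau(i)$ for all $i$
in some set $I$ on which $\sigma$ and $\tau$ differ. The resulting maps are
bijective if and only if $\sigma(I)=\tau(I)$, that is, if and only if $I$ is a
union of some of the $c$ cycles. An exchange along a cycle of length $\ell_a$
multiplies each of the two signs by $(-1)^{\ell_a-1}$. This proves (1) and (2).

For (3), write $D=\det X$. The product rule gives
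$\theta_{ij}^2(D^2)=2D\,\theta_{ij}^2D+2(\theta_{ij}D)^2$. Summing and using
\eqref{eq:euler}, we find
\[
2\Gamma=\Bigl(\sum_{i,j}\theta_{ij}^2-4n\Bigr)D^2 .
\]
In $\mu$ there are $2\ell$ variables with exponent one and $n-\ell$ with
exponent two. The operator in parentheses therefore multiplies $\mu$ by
$2\ell+4(n-\ell)-4n=-2\ell$.
\end{proof}

\section{The Congruence}

Modulo $2$ the permanent and the determinant agree. The next theorem shows that
the determinant and its first derivatives also control the permanent modulo~$4$.

\begin{theorem}\label{thm:cong}
Let $U=(u_{ij})$ be an $n\times n$ matrix over a ring in which $4=0$, and let
$Q=\adj U$. Then
\begin{equation}\label{eq:star}\tag{$*$}
\det U\cdot\per U=\det(U\circ U)+\sum_{i,j}u_{ij}^2\,q_{ji}^2-n(\det U)^2 .
\end{equation}
\end{theorem}

\begin{proof}
We must show that $\det X\cdot\per X\equiv\det(X\circ X)+\Gamma$ modulo $4$.
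Only monomials $\mu=x_\sigma x_\tau$ occur on either side, and
Lemma~\ref{lem:pairs} gives their coefficients.

If $c=0$, then $\mu=x_\sigma^2$. Its coefficient is $\sgn(\sigma)$ both in
$\det X\cdot\per X$ and in $\det(X\circ X)$, and it is zero in $\Gamma$.

If $c\ge1$, then $\mu$ is not a square and does not occur in $\det(X\circ X)$.
For $c=1$, its coefficients in $\det X\cdot\per X$ and in $\Gamma$ are both
congruent to $2$ modulo $4$ when $\ell$ is odd, and both congruent to $0$ when
$\ell$ is even. For $c\ge2$, both are divisible by $4$.
\end{proof}

\begin{example}
Let $U$ be the $4\times4$ integer matrix with zeros on the diagonal and ones
elsewhere. Then $\per U=9$ and $\det U=-3$, and the off-diagonal entries of $Q$
equal $-1$. The two sides of \eqref{eq:star} are $-27$ and $-3+12-36$.
\end{example}

\begin{sit}\label{sit:facts}
Two features of \eqref{eq:star} matter below. The cofactor $q_{ji}$ is needed
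only when $u_{ij}\neq0$. It is also needed only modulo $2$, because
$(a+2b)^2=a^2$ when $4=0$.

We record two further facts about rings in which $4=0$. Taylor expansion gives
\begin{equation}\label{eq:taylor}
\det(U+2N)=\det U+2\tr\bigl(\adj(U)N\bigr).
\end{equation}
Also, squaring is a ring endomorphism modulo $2$, so every minor of $U\circ U$
is congruent modulo $2$ to the square of the corresponding minor of $U$.
\end{sit}

For an $n\times n$ matrix $B=(b_{ij})$ and a variable $z$, define the monic
polynomials
\[
\chi_B(z)=\det(z\id+B),\qquad \pi_B(z)=\per(z\id+B).
\]

\begin{corollary}\label{cor:pencil}
Let $B$ be a matrix over a ring in which $4=0$, and let $Q=\adj(z\id+B)$. Then
\begin{equation}\label{eq:starstar}\tag{$**$}
\chi_B\,\pi_B=\chi_{B\circ B}(z^2)+\sum_{i,j}b_{ij}^2\,q_{ji}^2
+z^2\sum_i q_{ii}^2-n\chi_B^2 .
\end{equation}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:cong} to $U=z\id+B$. Here
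$U\circ U=z^2\id+B\circ B+2z\sum_i b_{ii}E_{ii}$. By the two facts in
\ref{sit:facts},
\[
\det(U\circ U)=\chi_{B\circ B}(z^2)+2z\sum_i b_{ii}\,q_{ii}^2 .
\]
On the other hand,
\[
\sum_{i,j}u_{ij}^2\,q_{ji}^2
=\sum_{i,j}b_{ij}^2\,q_{ji}^2+\sum_i(z^2+2zb_{ii})\,q_{ii}^2 .
\]
The terms carrying the factor $2z$ add up to a multiple of $4$.
\end{proof}

\section{The Algorithms}

\begin{sit}
For $d=2\cdot3^a$, the polynomial $\xi^d+\xi^{d/2}+1$ is irreducible over
$\mathbb F_2$, since $2$ is a primitive root modulo $3^{a+1}$. From now on,
\[
R=(\mathbb Z/4)[\xi]/(\xi^d+\xi^{d/2}+1),\qquad F=R/2R\cong\mathbb F_{2^d},
\]
and a bar denotes reduction modulo $2$. Multiplication by $2$ identifies $F$
with $2R$. An \emph{operation} is an arithmetic operation or zero test in $R$
or $F$, or a passage between $R$, $F$, and $2R$. Each one takes time polynomial
in $d$. The symbol $\Ot$ suppresses factors polynomial in $\log n$.
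\end{sit}

\begin{sit}
We use the following standard facts; see \cite{CK,GG}.
\begin{enumerate}
\item Polynomials of degree $O(n)$ over $R$ or $F$ can be multiplied, and
divided with remainder by a monic polynomial, in $O(\M(n))$ operations, where
$\M(n)=n\log n\log\log n$.
\item In $F[z]$, an inverse modulo a polynomial of degree $n$ can be found in
$O(n^2)$ operations.
\item If a sequence in $F$ satisfies a linear recurrence of order at most $n$,
then its minimal polynomial can be found from its first $2n$ terms in $O(n^2)$
operations (Berlekamp--Massey).
\item A nonzero polynomial of degree at most $k$ over $F$ vanishes at a
uniformly random point with probability at most $k/2^d$ (Schwartz--Zippel).
\end{enumerate}
\end{sit}

\begin{sit}
Let $B$ be an $n\times n$ matrix over $R$. Put $g=\one^T\adj(z\id+B)\one$ and
$h_k=\one^T(-B)^k\one$. As Laurent series in $1/z$,
\[
H=\sum_{k\ge0}h_kz^{-k-1}=g/\chi_B .
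\]
Call $B$ \emph{regular} if $\bar g$ and $\bar\chi_B$ are coprime in $F[z]$. The
minimal polynomial of the sequence $(\bar h_k)$ is the reduced denominator of
$\bar H$. So $B$ is regular exactly when this minimal polynomial has degree
$n$, in which case it equals $\bar\chi_B$.
\end{sit}

\begin{lemma}\label{lem:regular}
Let $B$ be an $n\times n$ matrix over $R$.
\begin{enumerate}
\item If $B$ is regular, then so is $B\circ B$.
\item If the off-diagonal entries of $B$ are fixed arbitrarily and the diagonal
entries are independent and uniform in $R$, then $B$ is regular with
probability at least $1-n^2/2^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing from $B$ to $B\circ B$ applies the Frobenius automorphism of $F$ to the
coefficients of $\bar g$ and $\bar\chi_B$. This gives (1).

If $B$ is not regular, then $(\bar h_k)$ satisfies a recurrence of order less
than $n$, so the Hankel determinant $\det(\bar h_{i+j})_{0\le i,j<n}$ vanishes.
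Regard this determinant as a polynomial in the diagonal entries
$\delta_a=\bar b_{aa}$. Each $\bar h_k$ is $\sum_a\delta_a^k$ plus terms of
lower degree. Hence the determinant has degree at most $n(n-1)$, and its part
of that degree is
\[
\det\Bigl(\sum_a\delta_a^{i+j}\Bigr)_{0\le i,j<n}
=\prod_{a<b}(\delta_a-\delta_b)^2\neq0 .
\]
Now (2) follows from the Schwartz--Zippel bound.
\end{proof}

\begin{lemma}\label{lem:charpoly}
Suppose that $B$ has at most $m$ nonzero entries, where $m\ge n$. In $O(mn)$
operations one can decide whether $B$ is regular and, if it is, compute
$\chi_B\in R[z]$.
\end{lemma}

\begin{proof}
Compute $h_0,\dots,h_{2n-1}$ by $2n-1$ products of $B$ with a vector, in
$O(mn)$ operations. Every later step takes $O(n^2)$ operations. The minimal
polynomial of $(\bar h_k)$ tells whether $B$ is regular. Assume that it is.
Then we know $\bar\chi_B$, and also $\bar g$, which is the polynomial part of
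$\bar\chi_B\bar H$.

Choose a monic lift $\chi_0\in R[z]$ of $\bar\chi_B$. Then
$\chi_B=\chi_0+2\eta$ with $\deg\eta<n$, and it remains to find $\bar\eta$. Let
$\rho$ be the remainder of $\bar\eta\bar g$ modulo $\bar\chi_B$. Since
\[
\chi_0H=g-2\eta H ,
\]
the part of $\chi_0H$ with negative powers of $z$ has coefficients in $2R$, and
under the identification of $2R$ with $F$ it is the expansion of
$\rho/\bar\chi_B$. Its coefficients at $z^{-1},\dots,z^{-n}$ involve only
$\chi_0$ and $h_0,\dots,h_{2n-1}$. Multiplying by $\bar\chi_B$, we recover
$\rho$ from these $n$ coefficients. Finally, $\bar\eta$ is the remainder of
$\rho\,\bar g^{-1}$ modulo $\bar\chi_B$.
\end{proof}

\begin{theorem}\label{thm:sparse}
Let $B$ be a regular $n\times n$ matrix over $R$ with at most $m$ nonzero
entries, where $m\ge n$. Then the polynomial $\pi_B=\per(z\id+B)\in R[z]$ can
be computed deterministically in $O(m\,\M(n))$ operations.
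\end{theorem}

\begin{proof}
By Lemmas \ref{lem:regular}(1) and \ref{lem:charpoly}, we can compute
$\chi_B=\sum_kc_kz^k$ and $\chi_{B\circ B}$ in $O(mn)$ operations. Write
$Q=\adj(z\id+B)=\sum_{k<n}Q_kz^k$. Comparing coefficients in
$(z\id+B)Q=Q(z\id+B)=\chi_B\id$ gives
\[
Q_{n-1}=\id,\qquad Q_{k-1}=c_k\id-BQ_k=c_k\id-Q_kB\qquad(1\le k<n).
\]
Thus the polynomial vectors $p=Q\one$ and $r^T=\one^TQ$ are obtained from
$2(n-1)$ products of $B$ or $B^T$ with a vector. This takes $O(mn)$ operations,
as does finding $g=\one^Tp$ and the inverse of $\bar g$ modulo $\bar\chi_B$.

Every entry of $Q$ has degree less than $n$. By Lemma~\ref{lem:rankone},
therefore, $\bar q_{ji}$ is the remainder of
\[
\bar p_j\,\bar r_i\,\bar g^{-1}\quad\text{modulo }\bar\chi_B .
\]
So any one $\bar q_{ji}$ costs $O(\M(n))$ operations. Squaring an arbitrary
lift of it gives $q_{ji}^2\in R[z]$ at the same cost.

We do this for the at most $m+n$ pairs $(i,j)$ with $b_{ij}\neq0$ or $i=j$, and
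evaluate the right side of \eqref{eq:starstar}. Division by the monic
polynomial $\chi_B$ then yields $\pi_B$.
\end{proof}

\begin{sit}
We turn to graphs, which are unweighted and have $n\ge2$ vertices and at most
$m$ edges or arcs, where $m\ge n$. Loops and repeated arcs play no role and are
discarded. Cycles and paths do not repeat vertices, and two opposite arcs form
a cycle of length two.

Fix a constant $\kappa\ge1$, and take the least $d=2\cdot3^a$ with
$2^d\ge13\,n^{\kappa+2}$. Then $d=O(\log n)$. The phrase \emph{with high
probability} will mean with probability at least $1-n^{-\kappa}$. An algorithm
that meets a matrix which is not regular stops and reports failure.
\end{sit}

\begin{corollary}\label{cor:even}
There is a randomized algorithm that, given a digraph $G$, runs in time
$\Ot(mn)$ and with high probability returns the length of a shortest even cycle
of $G$, or reports correctly that there is none.
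\end{corollary}

\begin{proof}
First let $B$ have independent indeterminates on the diagonal and at the arcs
of $G$, and zeros elsewhere. Over the integers,
\[
\pi_B-\chi_B=2\Phi,\qquad
\Phi=\sum_{\sigma\text{ odd}}\ \prod_i(z\id+B)_{i\sigma(i)} .
\]
A permutation contributes only if its cycles, other than fixed points, are
cycles of $G$. Its degree in $z$ is then its number of fixed points. Every odd
permutation has a cycle of even length, so $\Phi=0$ if $G$ has no even cycle.

Otherwise, let $\lambda$ be the least length of an even cycle. Then
$\deg_z\Phi\le n-\lambda$, and the coefficient of $z^{n-\lambda}$ is
\[
\sum_C\ \prod_{(i,j)\in C}b_{ij},
\]
where $C$ runs over the cycles of length $\lambda$. These monomials are
distinct, so this coefficient is a nonzero polynomial modulo $2$, of degree
$\lambda\le n$.

Now substitute independent uniform elements of $R$ for the indeterminates.
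Except with probability $(n^2+n)/2^d$, the matrix $B$ is regular and, if there
is an even cycle, the displayed coefficient has nonzero residue in $F$. Compute
$\pi_B-\chi_B$ by Theorem~\ref{thm:sparse} and Lemma~\ref{lem:charpoly}. If it
is zero, report that there is no even cycle. Otherwise return
$n-\deg(\pi_B-\chi_B)$.
\end{proof}

\begin{corollary}\label{cor:paths}
There is a randomized algorithm that, given an undirected graph $G$ and
distinct vertices $s_1,t_1,s_2,t_2$, runs in time $\Ot(mn)$ and with high
probability returns the least total length of two vertex-disjoint paths, one
from $s_1$ to $t_1$ and one from $s_2$ to $t_2$, or reports correctly that
there are no such paths.
\end{corollary}

\begin{proof}
Let $B$ be the symmetric matrix with one indeterminate for each edge of $G$,
further indeterminates on the diagonal, and zeros elsewhere. Put $U=z\id+B$.
For distinct vertices $i,j,k,l$, define
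\[
P(ij\mid kl)=\sum_{L,L'}b_L\,b_{L'}\per U_{L,L'} .
\]
The sum is over pairs of disjoint paths, with $L$ joining $i$ to $j$ and $L'$
joining $k$ to $l$. Here $b_L$ is the product of the variables on the edges of
$L$, and $U_{L,L'}$ is the principal submatrix of $U$ on the vertices that lie
on neither path. As $B$ is symmetric, $P(ij\mid kl)$ depends only on the two
unordered pairs $\{i,j\}$ and $\{k,l\}$.

Let $S(ij\mid kl)$ be the value at $U$ of $\partial_{ji}\partial_{lk}\per X$.
Its terms come from the permutations with $j\mapsto i$ and $l\mapsto k$.
Deleting these two arcs from such a permutation leaves two disjoint paths from
$\{i,k\}$ to $\{j,l\}$, together with a permutation of the other vertices.
Hence
\[
S(ij\mid kl)=P(ij\mid kl)+P(il\mid kj).
\]
Three instances of this give the identity of Bj\"orklund and Husfeldt \cite{BH},
\begin{equation}\label{eq:three}
S(s_1t_1\mid s_2t_2)+S(s_1t_1\mid t_2s_2)-S(s_1s_2\mid t_1t_2)
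=2P(s_1t_1\mid s_2t_2).
\end{equation}

If the required paths do not exist, the right side is zero. Otherwise let
$\lambda$ be their least total length. A pair of total length $\lambda'$
contributes to $P(s_1t_1\mid s_2t_2)$ a polynomial of degree $n-\lambda'-2$ in
$z$, with leading coefficient $b_Lb_{L'}$. Different pairs have different edge
sets. So $P(s_1t_1\mid s_2t_2)$ has degree $n-\lambda-2$, and its leading
coefficient is nonzero modulo $2$, of degree $\lambda\le n$.

The permanent has degree at most one in each entry, so
\[
S(ij\mid kl)=\sum_{\epsilon,\epsilon'\in\{0,1\}}(-1)^{\epsilon+\epsilon'}\,
\pi_{B+\epsilon E_{ji}+\epsilon'E_{lk}} .
\]
Thus the left side of \eqref{eq:three} is a signed sum of twelve polynomials
$\pi_{B'}$. Each $B'$ has $O(m)$ nonzero entries and the same diagonal as $B$.

Substitute independent uniform elements of $R$ for the indeterminates. Except
with probability $(12n^2+n)/2^d$, all twelve matrices are regular and, if the
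paths exist, the leading coefficient above has nonzero residue. Evaluate
\eqref{eq:three} by Theorem~\ref{thm:sparse}. If the result is zero, report
that there are no such paths. Otherwise return $n-2$ minus its degree.
\end{proof}

For dense input, \eqref{eq:star} can also be used directly. Let $\omega>2$ be a
constant such that $n\times n$ matrices over the rings $R$ can be multiplied in
$O(n^\omega)$ operations.

\begin{corollary}\label{cor:dense}
\begin{enumerate}
\item The permanent of an $n\times n$ matrix over $\mathbb Z/4$ can be computed
deterministically with $O(n^\omega)$ bit operations.
\item Whether a digraph has an even cycle can be decided, with high
probability, in time $\Ot(n^\omega)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Over $F$, one can find in $O(n^\omega)$ operations the rank of a matrix, a
nonsingular submatrix of that size, and, for an invertible matrix, its inverse
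and a factorization into two triangular matrices and a permutation matrix
\cite{IMH}. Suppose $U$ is a matrix over $R$ with $\bar U$ invertible. Lifting
these three factors and multiplying gives a matrix $U_0\equiv U\pmod 2$ whose
determinant is known, and \eqref{eq:taylor} then gives $\det U$. The same
applies to $U\circ U$. Since $\adj\bar U$ is known and $\det U$ is a unit,
\eqref{eq:star} gives $\per U$ in $O(n^\omega)$ operations.

For (2), choose $U$ with uniform entries on the diagonal and at the arcs, and
zeros elsewhere. Then $\bar U$ is invertible except with probability $n/2^d$.
As in Corollary~\ref{cor:even}, $\per U-\det U$ is twice the value of a
polynomial of degree $n$ that is zero if there is no even cycle, and nonzero
modulo $2$ if there is one.

For (1), take $d=6$ and let $c$ be the corank of $\bar U$. The sign of a
permutation with $k$ inversions is $1+2k$ modulo $4$, so
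\begin{equation}\label{eq:inv}
\per X\equiv\det X+2\sum_{i<j,\ k>l}x_{ik}x_{jl}\,
\partial_{ik}\partial_{jl}\det X\pmod 4 .
\end{equation}
If $c\ge3$, then $\det U=0$ and all minors of size $n-2$ are even, so
$\per U=0$. If $c\le2$, let $E$ be a sum of $c$ matrix units that match up the
rows and columns outside a nonsingular submatrix of $\bar U$ of size $n-c$.
Then $\det(\bar U+zE)$ is a nonzero polynomial of degree $c$, and $\per(U+zE)$
has degree at most two. Among five elements of $R$ with distinct residues, at
least three make $U+zE$ invertible. Evaluate the permanent at those three and
interpolate at $z=0$, which is possible because their differences are units.
\end{proof}

\begin{remark}
Corollaries \ref{cor:even} and \ref{cor:paths} return the optimal length
$\lambda$. An optimal cycle or pair of paths can be extracted with
$O(\lambda\log n)$ calls. List the edges, and find by binary search the
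shortest initial segment that, together with the edges already selected,
contains an optimal solution. If it is empty, stop. Otherwise select its last
edge, discard the later ones, and repeat. Each selected edge lies in every
optimal solution that remains, so at most $\lambda$ edges are selected. We do
not know how to avoid this extra factor, nor how to remove the randomness.
\end{remark}

\begin{remark}
Subdividing every arc of a digraph doubles the length of each cycle. For
$m=O(n)$, an algorithm for Corollary~\ref{cor:even} with running time
$O(n^{2-\varepsilon})$ would therefore measure the shortest directed cycle in
the same time. To our knowledge no such algorithm is known.
\end{remark}

\begin{remark}
Robertson, Seymour, and Thomas \cite{RST}, and independently McCuaig
\cite{McC}, showed that the existence of an even directed cycle can be decided
in deterministic polynomial time; the algorithm of \cite{RST} takes time
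$O(n^3)$. Vazirani and Yannakakis \cite{VY} related even cycles to the
difference between permanent and determinant, and Valiant \cite{Val} computed
permanents modulo a fixed power of $2$ in polynomial time.

Bj\"orklund and Husfeldt \cite{BH} used \eqref{eq:three} to give the first
randomized polynomial-time algorithm for shortest two disjoint paths.
Bj\"orklund, Husfeldt, and Kaski \cite{BHK} gave the first for the shortest
even cycle, with running time $\Ot(n^{3+\omega})$. The reductions in
Corollaries \ref{cor:even} and \ref{cor:paths}, and the use of random elements
of $R$, come from these two papers. We also recall, without being able to
supply the reference, a 2026 preprint that reaches $\Ot(n^4)$ for the shortest
even cycle by expressing $\Phi$ through the inverse matrix, along the lines of
\eqref{eq:inv}. We claim no priority for that idea. The bound obtained here is
$\Ot(n^3)$ for all graphs and $\Ot(n^2)$ for sparse ones.

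Lemma~\ref{lem:charpoly} is Wiedemann's method \cite{Wie} followed by one
lifting step. Karczmarz and Sankowski \cite{KS} showed, by way of the Frobenius
normal form, that one entry of all powers of a generic matrix can be read off
in nearly linear time; Lemma~\ref{lem:rankone} serves the same purpose here.
Finally, Borchardt \cite{Bor} proved that $\det U\cdot\per U=\det(U\circ U)$
for Cauchy matrices. Theorem~\ref{thm:cong}, which we have not seen elsewhere,
supplies the correction term modulo $4$ for an arbitrary matrix.
\end{remark}

\end{document}
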